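\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{introfree}{Theorem~\ref{thm:free}}
\newtheorem*{introexample}{Theorem~\ref{thm:example}}
\newtheorem*{introaccess}{Theorem~\ref{thm:access}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
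\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\symdiff}{\mathbin{\vartriangle}}
\DeclareMathOperator{\diam}{diam}

\title{Groups integrably measure equivalent to a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We determine the finitely generated groups that are integrably measure equivalent to the free
  group \(\F_2\).  They are the nonamenable fundamental groups of finite graphs of groups whose edge
  groups are finite and whose vertex groups satisfy a summability condition on F{\o}lner sets.  This
  settles a problem raised by Lewis Bowen.  The class is larger than expected: \(\Z^2 * \Z\) is even
  integrably orbit equivalent to \(\F_2\), contrary to a published rigidity statement.  We also
  prove that accessibility is an invariant of integrable measure equivalence.

  The main tool is an accessibility criterion: a finitely generated group is accessible as soon as
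  its commensurated subsets are spanned by an invariant random family in which each edge of the
  Cayley graph is cut by a finite expected number of sets.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Measured group theory asks which features of a group can be read off from the orbits of its
measure-preserving actions.  For free groups, measure equivalence retains rather little.  The class
of \(\F_2\) contains surface groups, free products of infinite amenable groups, and many
others~\cite{Gab}.  More geometry survives when the cocycles are required to have integrable word
length.  Bader, Furman, and Sauer~\cite{BFS} introduced this requirement and proved rigidity for
real hyperbolic lattices.  Austin~\cite{Aus} treated groups of polynomial growth, and Delabie,
Koivisto, Le Ma\^{\i}tre, and Tessera studied isoperimetry~\cite{DKLT} and
hyperbolicity~\cite{DKLT2} from the same point of view.

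Let \(\Lambda\) and \(\Gamma\) be finitely generated groups with left-invariant word metrics \(d\).
A \emph{coupling} from \(\Lambda\) to \(\Gamma\) is a standard \(\sigma\)-finite measure space
\((\Omega,\mu)\) with commuting free measure-preserving actions of the two groups, together with
Borel fundamental domains \(X\) for \(\Gamma\) and \(Y\) for \(\Lambda\), where \(0<\mu(X)<\infty\).
Each \(\omega\in\Omega\) determines maps \(\varphi_\omega:\Lambda\to\Gamma\) and
\(\psi_\omega:\Gamma\to\Lambda\) by
\[g^{-1}\omega\in\varphi_\omega(g)X,\qquad \gamma^{-1}\omega\in\psi_\omega(\gamma)Y.\]
The coupling is \emph{integrable} if, for the chosen generating set \(S\) of \(\Lambda\),
\[\norm{\varphi}_1=\sum_{s\in S}\int_X d\bigl(\varphi_x(1),\varphi_x(s)\bigr)\,d\mu(x)<\infty.\]
Following~\cite{DKLT}, we then call \(\Lambda\) an \emph{integrable measure subgroup} of \(\Gamma\).
The groups are \emph{integrably measure equivalent} if the same data also form an integrable coupling
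from \(\Gamma\) to \(\Lambda\).  They are \emph{integrably orbit equivalent} if they have free
probability measure-preserving actions with the same orbits and with orbit cocycles of integrable
word length.  This corresponds to the case \(X=Y\).

The model for what follows is quasi-isometric rigidity.  A finitely generated group is
\emph{accessible} if it is the fundamental group of a finite graph of groups whose edge groups are
finite and whose vertex groups have at most one end.  Dunwoody proved that finitely presented groups
are accessible~\cite{Dun85} and that finitely generated groups need not be~\cite{Dun93}.  Thomassen
and Woess~\cite{TW} showed that accessibility is a quasi-isometry invariant, and it is classical
that a group quasi-isometric to a free group is virtually free.

Bowen~\cite{Bow} took up the integrable counterpart of the last statement.  He proved that a
bounded-to-one integrable cocycle, which he calls a strict integrable embedding, extends to the end
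compactifications.  His main theorem asserts that an accessible group with such an embedding into a
free group is virtually free.  In particular, this would hold for every accessible group that is
integrably orbit equivalent to a free group.  He asked whether accessibility has to be assumed,
whether strictness can be dropped, and whether orbit equivalence can be weakened to measure
equivalence~\cite[\S1.2]{Bow}.

We resolve these questions by describing all the groups concerned.  For a finite subset \(F\) of a
finitely generated group \(P\), let \(\partial F\) be its edge boundary in the Cayley graph, and put
\[\eps_P(v)=\min\bigl\{\abs{\partial F}/\abs{F} : 1\le\abs{F}\le v\bigr\}.\]
We say that \(P\) has \emph{summable profile} if \(\sum_{k\ge0}\eps_P(2^k)<\infty\).  This does not
depend on the generating set.

\begin{introfree}
  For a finitely generated nonamenable group \(\Lambda\), the following are equivalent.
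  \begin{enumerate}
  \item \(\Lambda\) is integrably measure equivalent to \(\F_2\).
  \item \(\Lambda\) is an integrable measure subgroup of \(\F_2\).
  \item \(\Lambda\) is the fundamental group of a finite graph of groups whose edge groups are
    finite and whose vertex groups have summable profile.
  \end{enumerate}
\end{introfree}

Thus accessibility is automatic, and a one-sided hypothesis with no bound on multiplicities is
enough.  Virtually nilpotent groups have summable profile, since \(\eps_P(v)\) is then bounded by a
multiple of a negative power of \(v\).  Groups of exponential growth do not, since
\(\eps_P(2^k)\ge c/k\) for them~\cite{CS}.  So the free product of \(\Z\) with the Heisenberg group
is integrably measure equivalent to \(\F_2\), while its free product with \(\mathrm{BS}(1,2)\) or
with a lamplighter group is not.  For linear \(\Lambda\), condition~(3) says that the vertex groups
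are virtually nilpotent.  The gap conjecture for F{\o}lner functions (see~\cite{Gri}) predicts that
it always does.

These examples conflict with the main theorem of~\cite{Bow}, and the conflict persists for orbit
equivalence.

\begin{introexample}
  For every \(q\ge2\), the groups \(\Z^q*\Z\) and \(\F_2\) have free ergodic probability
  measure-preserving actions with the same orbits such that both orbit cocycles have word length in
  \(\LL^p\) for all \(p<q\).
\end{introexample}

Hence \cite[Thm.~1.1]{Bow} is false as stated.  The proof of Theorem~\ref{thm:example} is explicit
and independent of the rest of the paper, and Remark~\ref{rem:gap} locates the faulty step
in~\cite{Bow}.  By Theorem~\ref{thm:free}, virtual freeness does follow for groups with no one-ended
subgroup of subexponential growth, without any assumption of accessibility.

The method also gives the measured analogue of the theorem of Thomassen and Woess.

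\begin{introaccess}
  A finitely generated group that is integrably measure equivalent to an accessible group is
  accessible.
\end{introaccess}

Our starting point is Slutsky's proof of Belinskaya's theorem for flows~\cite{Slu}.  There, a
half-orbit of one flow is read in the time coordinate of the other.  The norm formula
of~\cite[Prop.~6.8]{LMS} turns the \(\LL^1\) hypothesis into a bound on the average symmetric
difference of this set with its translates, and a commensuration criterion identifies the set.  We
follow the same plan, with half-lines replaced by arbitrary commensurated subsets of a group.  Such
sets can no longer be listed, and the new ingredient is the criterion of
Section~\ref{sec:criterion}, which shows that the averaged bound forces the group to be accessible.

Several other ideas are borrowed.  For bounded-to-one cocycles, Lemma~\ref{lem:norm} is essentially
Bowen's count in~\cite[Lem.~3.3]{Bow}.  The use of von Neumann dimension to control splittings over
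finite subgroups goes back to Linnell~\cite{Lin}, and~\eqref{eq:dimension} is a form of the
\(\ell^2\) Euler characteristic formula~\cite{CG}.  The hierarchical partitions of
Section~\ref{sec:class} are in the spirit of~\cite{BLPS} and of the F{\o}lner tilings
of~\cite{DKLT}.  They are built by ball growing~\cite{LR} and by the least-label rule
of~\cite{CKR}.

\subsection*{Use of AI tools}
The results and the text of this paper were produced by an AI system (Claude, Anthropic).

\section{An accessibility criterion}
\label{sec:criterion}

Let \(\Lambda\) be an infinite group with a finite generating set \(S\not\ni1\).  Its Cayley graph
has edge set \(E=\Lambda\times S\), where \((g,s)\) joins \(g\) to \(gs\), and \(\Lambda\) acts
freely on \(E\) from the left.  For a function \(f\) on \(\Lambda\), put
\(\nabla f(g,s)=f(gs)-f(g)\).  The boundary \(\partial A\) of \(A\subseteq\Lambda\) is the support of
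\(\nabla\1_A\), so that
\[\abs{\partial A}=\sum_{s\in S}\abs{A\symdiff As^{-1}}.\]
We call \(A\) a \emph{cut} if \(\partial A\) is finite, that is, if \(A\) is commensurate with its
right translates.  The cuts form a countable Boolean algebra \(\cB\).  A cut is \emph{proper} if
\(\partial A\neq\varnothing\).  In that case the stabilizer of the pair \(\{A,\Lambda\setminus A\}\)
acts freely on \(\partial A\), and so has order at most \(\abs{\partial A}\).

Let \(\cB_n\) be the subalgebra generated by the cuts with \(\abs{\partial A}\le n\).  We always take
\(n\ge2\abs{S}\), so that \(\cB_n\) contains the finite sets.  We use two known results.
\begin{itemize}
\item The group \(\Lambda\) is accessible if and only if \(\cB=\cB_n\) for some
  \(n\)~\cite[Thms.~1.1 and~7.6]{TW}.
\item There are invariant families \(\cE_n\subseteq\cE_{n+1}\) of proper cuts, closed under
  complements, such that \(\cE_n\) generates \(\cB_n\), consists of finitely many orbits of cuts with
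  \(\abs{\partial A}\le n\), and is nested: any two members become disjoint after suitable
  complementation.  The family \(\cE_n\) is the set of oriented edges of a \(\Lambda\)-tree \(T_n\)
  with a base vertex \(o\), the cut corresponding to a half-tree \(H\) being \(\{g:go\in H\}\).  The
  tree \(T_n\) is obtained from \(T_{n+1}\) by collapsing the edges outside \(\cE_n\).
  See~\cite[\S II.1 and Thm.~II.2.20]{DD} and~\cite{TW}.
\end{itemize}
If \(A\) and \(B\) are nested, then \(\1_A\1_B\) is one of \(0\), \(\1_A\), \(\1_B\), and
\(\1_A+\1_B-1\).  Consequently,
\begin{equation}
  \label{eq:span}
  \1_B\in\operatorname{span}\{\1_A:A\in\cE_n\}\quad\text{for every }B\in\cB_n.
\end{equation}
We also recall two facts about a decomposition of \(\Lambda\) as a finite graph of groups with finite
edge groups.  Its vertex groups are finitely generated, and any splitting of a vertex group over a
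finite subgroup can be used to refine it.  Finite groups will count as virtually cyclic.

To see what the criterion should say, suppose first that an invariant family of proper cuts generates
\(\cB\), and that each edge lies in the boundary of finitely many of its members.  Every orbit in the
family has a member whose boundary contains one of the edges \((1,s)\).  So there are finitely many
orbits, and \(\cB=\cB_n\) for some \(n\).  For a random family this count breaks down, because an
orbit may be present with very small probability.  The next lemma provides a substitute.

Let \(V\) and \(V_n\) be the closed subspaces of \(\ell^2(E)\) spanned by the vectors \(\nabla\1_A\)
with \(A\in\cB\) and \(A\in\cB_n\), respectively.  We write \(\dim\) for von Neumann dimension.  It
is additive, vanishes only on the zero module, and satisfies the rank--nullity formula for bounded
equivariant maps~\cite[\S1.1]{Luck}.

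\begin{lemma}
  \label{lem:gap}
  If \(\Lambda\) is not accessible, then
  \[\dim V_{n+1}-\dim V_n\ge\frac{1}{6(n+1)}\quad\text{for infinitely many }n.\]
\end{lemma}

\begin{proof}
  For a cocompact action of a group \(G\) on a tree \(T\) with finite edge stabilizers, put
  \[b(G,T)=\sum_e\frac1{\abs{G_e}}-\sum_v\frac1{\abs{G_v}}.\]
  The sums run over orbit representatives of unoriented edges and of vertices, \(G_e\) is the setwise
  stabilizer, and \(1/\infty=0\).  We first show that
  \begin{equation}
    \label{eq:dimension}
    \dim V_n=1+b(\Lambda,T_n).
  \end{equation}
  Let \(\cH\) be the Hilbert space of functions on the vertices of \(T_n\) with square-summable
  gradient, modulo constants.  As \(T_n\) is a tree, this is the space of antisymmetric \(\ell^2\)
  functions on oriented edges.  It is spanned by the indicators of half-trees and has dimension
  \(\sum_e1/\abs{\Lambda_e}\).  For a vertex \(v\), write \(h_v(g)=h(gv)\).  Since edge stabilizers
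  are finite, \(h\mapsto h_v-h_w\) is a bounded map \(\cH\to\ell^2(\Lambda)\) for adjacent \(v,w\),
  and hence for all \(v,w\).  Therefore
  \[\cH\oplus\ell^2(\Lambda)\to\ell^2(E),\qquad(h,f)\mapsto\nabla(h_o-f),\]
  is bounded and equivariant.  By~\eqref{eq:span}, the closure of its range is \(V_n\).  A pair lies
  in the kernel exactly when the additive constant in \(h\) can be chosen so that \(h_o=f\).  The
  kernel is thus isomorphic to the space of functions \(h\) with \(h_v\in\ell^2(\Lambda)\) for all
  \(v\).  Such a function amounts to a choice, for each orbit representative \(v\), of a right
  \(\Lambda_v\)-invariant element of \(\ell^2(\Lambda)\).  So the kernel has dimension
  \(\sum_v1/\abs{\Lambda_v}\), and~\eqref{eq:dimension} follows.

  Next, suppose that the edge stabilizers of \(G\) in \(T\) have order at most \(N\).  We claim that
  \(b(G,T)+1/\abs{G}\) is nonnegative, and that it is at least \(1/(6N)\) unless \(G\) fixes a point
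  or is virtually cyclic.  Subdividing the edges removes inversions and does not change \(b\).  In
  the quotient graph of groups, contracting a non-loop edge whose group equals that of an endpoint
  does not change \(b\) either.  Perform such contractions for as long as possible.  If no edge
  remains, then \(G\) fixes a point and \(b=-1/\abs{G}\).  Otherwise
  \[b=\sum_e\frac1{\abs{G_e}}\Bigl(1-\frac1{p_e}-\frac1{q_e}\Bigr),\]
  where \(p_e\) and \(q_e\) are the values of \(\deg(v)\,[G_v:G_e]\) at the two endpoints \(v\) of
  \(e\), with degrees taken in the quotient graph.  These values lie in \(\{2,3,\dots,\infty\}\), so
  each bracket is either \(0\) or at least \(1/6\).  If all the brackets vanish, then the
  Bass--Serre tree is a line and \(G\) is virtually cyclic.  This proves the claim.

  For a vertex \(v\) of \(T_n\), let \(T^v\) be the subtree of \(T_{n+1}\) that collapses to \(v\).
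  Sorting the orbits of \(T_{n+1}\) by their images in \(T_n\), we obtain
  from~\eqref{eq:dimension} that
  \[\dim V_{n+1}-\dim V_n=\sum_v\Bigl(b(\Lambda_v,T^v)+\frac1{\abs{\Lambda_v}}\Bigr).\]
  The claim applies to each term with \(N=n+1\).

  Suppose now that the inequality in the statement fails for all \(n\ge n_0\).  Let \(P\) be a vertex
  stabilizer of \(T_{n_0}\) that is not virtually cyclic.  If \(P\) is the stabilizer of a vertex
  \(v\) of \(T_n\), with \(n\ge n_0\), then it fixes a point of \(T^v\).  This point is a vertex
  because \(P\) is infinite, and its stabilizer is \(P\).  By induction, \(P\) fixes a vertex in
  every \(T_n\).  Let \(h\) be the indicator of a half-tree of \(T_n\), and let \(v\) be fixed by
  \(P\).  Then \(h_o-h_v\) has finite support and \(h_v\) is constant on \(P\).  So every member of
  \(\cE_n\) meets \(P\) in a finite or cofinite subset of \(P\).  As \(n\) is arbitrary, every cut
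  has this property.

  If \(P\) split nontrivially over a finite subgroup, we could refine \(T_{n_0}\) to a
  \(\Lambda\)-tree with finite edge stabilizers on which some \(g\in P\) is hyperbolic.  A half-tree
  bounded by an edge of the axis would give a cut that contains \(g^k\) but not \(g^{-k}\) for all
  large \(k\), which is impossible.  By Stallings's theorem, \(P\) is one-ended.  The other vertex
  stabilizers of \(T_{n_0}\) are virtually cyclic and can be split into finite groups.  Hence
  \(\Lambda\) is accessible.
\end{proof}

Let \(\Lambda\) act on a probability space \((X,\mu)\), preserving the measure.  A \emph{random
family of cuts} is a map \(x\mapsto W_x\subseteq\cB\) such that \(W_{gx}=gW_x\) and the sets
\(X_A=\{x:A\in W_x\}\) are measurable.  We denote by \(U_x\subseteq V\) the closed span of the
vectors \(\nabla\1_A\), where \(A\) is finite or belongs to \(W_x\).

The crossed product \(\LL^\infty(X)\rtimes\Lambda\) acts on \(\LL^2(X;\ell^2(E))\) by multiplication
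and by the diagonal action of \(\Lambda\), giving \(\abs{S}\) copies of its standard representation.
A measurable equivariant field of closed subspaces of \(\ell^2(E)\), with orthogonal projections
\(Q_x\), defines a submodule of dimension
\(\sum_s\int\langle Q_x\delta_{(1,s)},\delta_{(1,s)}\rangle\,d\mu\).  For a constant field this is
the dimension used above, and it has the same formal properties.

\begin{corollary}
  \label{cor:criterion}
  Suppose that \(\Lambda\) has a random family of cuts such that \(U_x=V\) almost everywhere and
  \[I=\sum_{s\in S}\int_X\abs{\{A\in W_x:(1,s)\in\partial A\}}\,d\mu(x)<\infty.\]
  Then \(\Lambda\) is accessible.
\end{corollary}

\begin{proof}
  In the sums below, \(A\) runs over orbit representatives of proper cuts, and \(\Lambda_A\) is the
  stabilizer of \(A\).  There are \(\abs{\partial A}\) pairs \((g,s)\) with
  \((1,s)\in\partial(gA)\).  Hence
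  \[I=\sum_A\abs{\partial A}\,\tau_A,\qquad\text{where }\tau_A=\mu(X_A)/\abs{\Lambda_A}.\]
  Let \(Q\) be the orthogonal projection onto \(V\ominus V_n\), and put
  \(u_A=\1_{X_A}\otimes Q\nabla\1_A\).  This vector is fixed by the projection
  \(\1_{X_A}\abs{\Lambda_A}^{-1}\sum_{g\in\Lambda_A}g\) of the crossed product, whose trace is
  \(\tau_A\).  So the closed submodule generated by \(u_A\) has dimension at most \(\tau_A\).

  The vectors \(u_A\) with \(\abs{\partial A}>n\) generate \(\LL^2(X;V\ominus V_n)\).  Indeed, let
  \(\xi\) be an element of this module that is orthogonal to the submodule they generate.  For almost
  every \(x\), the vector \(\xi(x)\) is orthogonal to \(\nabla\1_B\) for all \(B\in W_x\) with
  \(\abs{\partial B}>n\).  It is also orthogonal to \(V_n\), hence to \(U_x=V\), and so it vanishes.
  It follows that
  \[(n+1)(\dim V-\dim V_n)\le\sum_{\abs{\partial A}>n}\abs{\partial A}\,\tau_A.\]
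  The right-hand side tends to \(0\) as \(n\to\infty\).  By Lemma~\ref{lem:gap}, \(\Lambda\) is
  accessible.
\end{proof}

\section{Accessibility under integrable measure equivalence}
\label{sec:accessibility}

Fix an integrable coupling from \(\Lambda\) to \(\Gamma\), normalized so that \(\mu(X)=1\).  For
\(\lambda\in\Lambda\) and \(\gamma\in\Gamma\), the definitions give
\begin{equation}
  \label{eq:equivariance}
  \varphi_{\lambda\gamma\omega}(\lambda g)=\gamma\varphi_\omega(g),\qquad
  \psi_{\lambda\gamma\omega}(\gamma h)=\lambda\psi_\omega(h).
\end{equation}
The group \(\Lambda\) acts on \(X\cong\Gamma\backslash\Omega\), preserving \(\mu\).
By~\eqref{eq:equivariance}, any object built from \(\varphi_x\) and \(\psi_x\) in a way that is
unaffected by left translations of \(\Gamma\) depends \(\Lambda\)-equivariantly on \(x\in X\).

The following identity takes the place of the norm formula used in~\cite{Slu}.

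\begin{lemma}
  \label{lem:norm}
  For every cut \(H\) of \(\Gamma\),
  \[\int_Y\abs{\partial\varphi_y^{-1}(H)}\,d\mu(y)
    =\sum_{s\in S}\int_X\abs{\{\gamma:(1,s)\in\partial\varphi_x^{-1}(\gamma H)\}}\,d\mu(x)
    \le\abs{\partial H}\,\norm{\varphi}_1.\]
  For almost every \(\omega\), the map \(\varphi_\omega\) is finite-to-one and pulls every cut back
  to a cut.
\end{lemma}

\begin{proof}
  Every measurable \(u\ge0\) on \(\Omega\) satisfies
  \[\int_Y\sum_{\lambda\in\Lambda}u(\lambda^{-1}y)\,d\mu(y)=\int_\Omega u\,d\mu
    =\int_X\sum_{\gamma\in\Gamma}u(\gamma^{-1}x)\,d\mu(x).\]
  For \(u(\omega)=\sum_s\abs{\1_H(\varphi_\omega(s))-\1_H(\varphi_\omega(1))}\), this is the stated
  equality, by~\eqref{eq:equivariance}.  An edge of the Cayley graph of \(\Gamma\) lies in
  \(\partial(\gamma H)\) for at most \(\abs{\partial H}\) elements \(\gamma\).  Summing along a
  geodesic from \(\varphi_x(1)\) to \(\varphi_x(s)\) gives the inequality.  For
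  \(u=\1_{\gamma X}\), we get \(\int_Y\abs{\varphi_y^{-1}(\gamma)}\,d\mu=1\).  There are countably
  many cuts, so the last assertion holds almost everywhere on \(Y\).  It is \(\Lambda\)-invariant,
  and therefore holds almost everywhere on \(\Omega\).
\end{proof}

In particular, if \(\cE\) is a union of finitely many \(\Gamma\)-orbits of cuts, then
\begin{equation}
  \label{eq:family}
  W_x=\{\varphi_x^{-1}(H):H\in\cE\}
\end{equation}
is a random family of cuts of \(\Lambda\) with \(I<\infty\).

\begin{theorem}
  \label{thm:access}
  A finitely generated group that is integrably measure equivalent to an accessible group is
  accessible.
\end{theorem}

\begin{proof}
  Let \(\Gamma\) be accessible, and let the coupling be integrable in both directions.  We may assume
  that the groups are infinite.  By~\eqref{eq:span}, there is a union \(\cE\) of finitely many orbits
  of cuts of \(\Gamma\) whose indicators span the indicators of all cuts of \(\Gamma\).  Define
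  \(W_x\) by~\eqref{eq:family}.  By Corollary~\ref{cor:criterion}, it suffices to show that each cut
  \(B\) of \(\Lambda\) satisfies \(\nabla\1_B\in U_x\) for almost every \(x\).

  Put \(\theta_x=\psi_x\circ\varphi_x\).  By Lemma~\ref{lem:norm} with the roles of the groups
  exchanged, \(\psi_x^{-1}(B)\) is a cut of \(\Gamma\).  So \(\theta_x^{-1}(B)\) is a cut of
  \(\Lambda\), and its indicator is a linear combination of indicators of members of \(W_x\).  It
  remains to prove that the cut \(D_x=B\symdiff\theta_x^{-1}(B)\) is almost surely finite.

  By~\eqref{eq:equivariance}, the distribution of \(d(g,\theta_x(g))\) does not depend on \(g\).  If
  \(g\in D_x\), then every path from \(g\) to \(\theta_x(g)\) meets the finite set \(\partial B\).
  Hence \(\mu(\{x:g\in D_x\})\to0\) as \(g\to\infty\).  It follows that \(\{x:D_x=D\}\) is null for
  every infinite set \(D\).  Since there are only countably many cuts, \(D_x\) is almost surely
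  finite.
\end{proof}

\section{Integrable measure subgroups of a free group}
\label{sec:subgroups}

We now take \(\Gamma=\F_2\), identified with its \(4\)-regular Cayley tree, and assume integrability
only from \(\Lambda\) to \(\F_2\).  The maps \(\psi_x\) need no longer pull cuts back to cuts, but a
truncation still gives the spanning hypothesis of the criterion.

\begin{proposition}
  \label{prop:one-sided}
  Every finitely generated integrable measure subgroup \(\Lambda\) of \(\F_2\) is accessible.
\end{proposition}

\begin{proof}
  We may assume that \(\Lambda\) is infinite.  Define \(W_x\) by~\eqref{eq:family}, where \(\cE\) is
  the family of half-trees.  For an edge \(e=(g,s)\in E\), let \(\sigma_e\) be the geodesic from
  \(\varphi_x(g)\) to \(\varphi_x(gs)\).  Fix \(L\ge1\), and call \(e\) \emph{short} if
  \(d(g,\psi_x(\gamma))\le L\) for every vertex \(\gamma\) of \(\sigma_e\).  Let \(R_x\) be the
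  coordinate projection of \(\ell^2(E)\) onto the short edges.  It depends equivariantly on \(x\).

  We claim that \(R_x\nabla\1_B\in R_xU_x\) for every cut \(B\).  Put \(h=\1_B\circ\psi_x\), and let
  \(Z\) be the finite set of edges \((g,s)\) such that \(\1_B\) is not constant on the ball of radius
  \(L\) about \(g\).  Let \(h'\) be a function on \(\F_2\) whose gradient agrees with that of \(h\)
  on the geodesics \(\sigma_e\), \(e\in Z\), and vanishes elsewhere.  It is a finite linear
  combination of indicators of half-trees.  Let \(f\) be equal to \(\1_B-h\circ\varphi_x\) at the
  endpoints of the edges of \(Z\), and to \(0\) elsewhere.  Then
  \[u=\nabla(h'\circ\varphi_x+f)\]
  belongs to \(U_x\) and agrees with \(\nabla\1_B\) on \(Z\).  If \(e=(g,s)\) is short and not in
  \(Z\), then \(h\) is constant along \(\sigma_e\), with value \(\1_B(g)=\1_B(gs)\).  So \(h'\) is
  constant along \(\sigma_e\), and \(f\) vanishes at \(g\) and \(gs\).  Thus
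  \(u(e)=0=\nabla\1_B(e)\), which proves the claim.

  Write \(U\) and \(R\) for the module and the operator defined by the fields \(U_x\) and \(R_x\).
  The claim gives
  \[\dim V-\dim\ker R\le\dim\overline{RV}\le\dim\overline{RU}\le\dim U.\]
  As \(L\to\infty\), the quantity \(\dim\ker R=\sum_s\mu(\{x:(1,s)\text{ is not short}\})\) tends to
  \(0\).  Since \(U_x\subseteq V\), we conclude that \(U_x=V\) almost everywhere, and
  Corollary~\ref{cor:criterion} applies.
\end{proof}

We turn to the vertex groups.  In a finitely generated group that is not virtually cyclic, the ball
of radius \(r\) has at least \(r^2/2\) elements~\cite{WD}.  In any finitely generated group, a finite
set \(F\) satisfies \(\abs{\partial F}\ge\abs{F}/(2r)\) whenever the ball of radius \(r\) has at
least \(2\abs{F}\) elements~\cite{CS}.  So finite subsets of a one-ended group satisfy
\begin{equation}
  \label{eq:isoperimetry}
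  \abs{\partial F}\ge\tfrac16\abs{F}^{1/2}.
\end{equation}
We shall often use the mass transport principle~\cite{BLPS}: if the elements of a countable group
send nonnegative masses to one another by an invariant random rule, then the expected mass sent by
the identity equals the expected mass that it receives.

\begin{proposition}
  \label{prop:profile}
  Every one-ended finitely generated integrable measure subgroup \(P\) of \(\F_2\) has summable
  profile.
\end{proposition}

\begin{proof}
  By Lemma~\ref{lem:norm}, for almost every \(x\), the preimage under \(\varphi_x\) of each half-tree
  is finite or cofinite.  Orient each edge of the tree toward the side with cofinite preimage.  A
  vertex has at most one outgoing edge, since two cofinite subsets of \(P\) intersect.  It has at
  least one, since \(P\) is infinite and \(\varphi_x\) is finite-to-one.  For \(g\in P\), let
  \(\gamma_0(g)=\varphi_x(g),\gamma_1(g),\dots\) be the directed ray from \(\varphi_x(g)\).  For
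  \(\gamma\in\F_2\), let \(F_\gamma\) be the set of \(g\) whose ray passes through \(\gamma\).  This
  is the preimage of the half-tree behind the edge leaving \(\gamma\), so it is finite.  Put
  \[F^j=F_{\gamma_j(1)},\qquad J(x)=\sum_{j\ge0}\frac{\abs{\partial F^j}}{\abs{F^j}}.\]

  Whenever \((g,s)\in\partial F_\gamma\), let \(g\) spread a unit of mass uniformly over
  \(F_\gamma\).  The identity sends \(\sum_sd(\varphi_x(1),\varphi_x(s))\) and receives \(J(x)\).
  Hence \(\int_XJ\,d\mu=\norm{\varphi}_1<\infty\).

  We next show that \(\abs{F^j}\) grows at most exponentially.  Let \(w_x(g)\) be the reciprocal of
  the size of the fiber of \(\varphi_x\) containing \(g\).  Fix \(j\), and let each \(g\) with
  \(\abs{F_{\gamma_j(g)}}>36^j\) spread the mass \(w_x(g)\) uniformly over \(F_{\gamma_j(g)}\).
  Exactly \(3^j\) vertices of the tree reach a given \(\gamma\) in \(j\) directed steps, so the
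  elements with \(\gamma_j(g)=\gamma\) send at most \(3^j\) in total.  By~\eqref{eq:isoperimetry},
  the identity receives at most
  \[3^j\sum_{i\,:\,\abs{F^i}>36^j}\frac1{\abs{F^i}}\le3^j\cdot6^{1-j}J(x).\]
  Integrating and summing over \(j\), we find that
  \[\int_Xw_x(1)\,\abs{\{j:\abs{F^j}>36^j\}}\,d\mu(x)\le12\norm{\varphi}_1.\]
  So there is an \(x\) for which \(J(x)<\infty\) and \(\abs{F^j}\le36^j\) for all large \(j\).  This
  gives \(\sum_j\eps_P(36^j)<\infty\).  Since \(\eps_P\) is nonincreasing, \(P\) has summable profile.
\end{proof}

\section{The integrable measure equivalence class of a free group}
\label{sec:class}

The couplings will be built from random trees.  Let \(G\) be a finitely generated group, acting on
\(G\times\N\) through the first coordinate.  We call the first coordinate \(a(v)\) of
\(v\in G\times\N\) its \emph{location}.  The \emph{length} of an edge \(\{v,w\}\) is
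\(d(a(v),a(w))\).  A \emph{tree model} of \(G\) is a \(G\)-invariant random pair \((T,f)\), where
\(T\) is a tree with vertices in \(G\times\N\) and \(f\) maps \(G\) to the vertices of \(T\), such
that
\begin{itemize}
\item[(T1)] the degrees of \(T\) are bounded by a deterministic constant;
\item[(T2)] \(\EE\sum_{a(v)=1}\bigl(1+\sum_{w\sim v}d(1,a(w))\bigr)<\infty\);
\item[(T3)] \(\EE\,d_T(f(g),f(h))<\infty\) for all \(g,h\in G\).
\end{itemize}
Here \(d_T\) is the graph metric of \(T\).  It is enough to check~(T3) for \(g=1\) and \(h\) a
generator.  In the constructions below we specify only the locations of vertices, and number the
vertices at each location in random order.  Choices among finitely many possibilities are always made
uniformly and independently, which preserves invariance.

\begin{lemma}
  \label{lem:tour}
  Let \(C\) be a finite connected subset of a one-ended group, let \(R\subseteq C\) be nonempty, and
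  let \(r\ge1\) be an integer.  Then \(R\) has an enumeration \(a_1,\dots,a_m\) with
  \[\sum_{i<m}d(a_i,a_{i+1})\le10r\bigl(2\abs{C}/r^2+\abs{\partial C}+m\bigr).\]
\end{lemma}

\begin{proof}
  Let \(N\) be a maximal subset of \(C\) with pairwise distances greater than \(2r\).  The balls of
  radius \(r\) about its points are disjoint, and each either lies in \(C\) or contains an edge of
  \(\partial C\).  Hence \(\abs{N}\le2\abs{C}/r^2+\abs{\partial C}\).  Every point of the connected
  set \(C\) is within \(2r\) of \(N\), so joining the points of \(N\cup R\) at distance at most
  \(5r\) gives a connected graph.  Walk around a spanning tree of this graph, and list the points of
  \(R\) in order of first visit.
\end{proof}

\begin{lemma}
  \label{lem:model}
  A finitely generated group \(P\) with at most one end and with summable profile has a tree model in
  which \(a(f(g))=g\) for all \(g\).
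\end{lemma}

\begin{proof}
  If \(P\) is finite, take a path through its elements in random order.  Assume that \(P\) is
  one-ended.  The letter \(K\) denotes constants depending only on \(P\) and its generating set
  \(S\).  For \(j\ge1\), let \(k_j\) be the least \(k\ge0\) with \(\eps_P(2^k)\le2^{-j}\).  This is
  also the number of \(k\ge0\) with \(\eps_P(2^k)>2^{-j}\), so
  \begin{equation}
    \label{eq:kj}
    \sum_j2^{-j}k_j\le2\sum_k\eps_P(2^k)<\infty.
  \end{equation}
  In particular, \(k_j\le K2^j\).

  We first find nonempty sets \(F_j\subseteq P\) with
  \begin{equation}
    \label{eq:folner}
    \abs{F_j}\le2^{k_j},\qquad\abs{\partial F_j}\le3\cdot2^{-j}\abs{F_j},\qquad\diam F_j\le K4^j.
  \end{equation}
  Put \(\delta=2^{-j}\), and choose \(F\) with \(1\le\abs{F}\le2^{k_j}\) and
  \(\abs{\partial F}\le\delta\abs{F}\).  Remove pieces from \(F\) one at a time, as follows.  If
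  \(F'\) is what remains, pick \(g\in F'\), and let \(B_r\) be the set of points of \(F'\) within
  distance \(r\) of \(g\).  Remove the first \(B_r\) that is joined to \(F'\setminus B_r\) by at most
  \(\delta\abs{B_r}\) edges.  For each \(r'<r\) we have
  \(\abs{B_{r'+1}}\ge(1+\delta/(2\abs{S}))\abs{B_{r'}}\), so \(r\le Kk_j/\delta\le K4^j\).  The
  boundaries of the pieces have total size at most \(3\delta\abs{F}\).  One of the pieces therefore
  satisfies~\eqref{eq:folner}.

  For each \(j\ge1\), give the elements of \(P\) independent uniform labels in \([0,1]\), and let
  \(c_j(g)\) be the element of \(gF_j^{-1}\) with the least label.  Then
  \[\PP\bigl(c_j(1)\ne c_j(s)\bigr)\le\abs{F_j\symdiff F_js^{-1}}/\abs{F_j}.\]
  Let \(\cP_j\) be the partition of \(P\) into the components of the graph formed by the edges
  \((g,s)\) with \(c_i(g)=c_i(gs)\) for all \(i\ge j\).  Each of its classes is connected and lies in
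  a left translate of \(F_j\).  Let \(\cP_0\) be the partition into singletons.  For all \(j\ge0\),
  the partition \(\cP_j\) refines \(\cP_{j+1}\), and
  \begin{equation}
    \label{eq:separation}
    \sum_{s\in S}\PP(1\text{ and }s\text{ lie in different classes of }\cP_j)\le K2^{-j}.
  \end{equation}
  So almost surely any two elements of \(P\) eventually lie in the same class.

  Suppose that a quantity \(w(C)\ge0\) is attached invariantly to the classes of \(\cP_j\).  Its
  \emph{density} is the expectation of \(w(C)/\abs{C}\) for the class \(C\) of the identity.  By mass
  transport, this is the expected amount placed at the identity under any invariant way of
  distributing each \(w(C)\) over \(C\).  The density of \(\abs{C}\) is \(1\).
  By~\eqref{eq:separation}, the density of \(\abs{\partial C}\) is at most \(K2^{-j}\).  The same
  bound holds for the constant \(1\), since \(\abs{\partial C}\ge1\).  Consequently, the number
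  \(m(C)\) of classes of \(\cP_j\) inside a class \(C\in\cP_{j+1}\) has density at most \(K2^{-j}\).

  We now build \(T\), giving each class a \emph{root} located in that class.  The root of \(\{g\}\)
  is a vertex \(f(g)\) located at \(g\).  Given \(C\in\cP_{j+1}\), list the roots of its \(m=m(C)\)
  subclasses in an order provided by Lemma~\ref{lem:tour} with \(r=\lceil2^{j/2}\rceil\).  Let
  \(\ell(C)\) be the sum of the distances between consecutive locations in the list.  By the
  preceding paragraph, \(\ell(C)\) has density at most \(K2^{-j/2}\).  Split the list into
  consecutive pairs, the last entry possibly being alone.  Join the members of each pair, and
  likewise the lone entry, to a new vertex with the same location as the first member.  Repeat with
  the list of new vertices until a single vertex remains, and make it the root of \(C\).  This takes
  \(\lceil\log_2m\rceil\le k_{j+1}\) rounds and creates at most \(2m\) vertices.  The union over all
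  \(j\) and \(C\) is a tree \(T\) with degrees at most \(3\), so~(T1) holds.

  Number the rounds within \(C\) by \(i=0,1,\dots\).  The edges of positive length created in round
  \(i\) span disjoint intervals of the original list, so their total length is at most \(\ell(C)\).
  There are at most \(m2^{-i}\) of them, and each has length at most \(K4^j\)
  by~\eqref{eq:folner}.  Using the first bound for \(i<2j\) and the second for \(i\ge2j\), we see
  that the edges created within \(C\) have total length at most \(2j\ell(C)+Km(C)\).  The
  expectation in~(T2) is therefore at most \(K\sum_j(j2^{-j/2}+2^{-j})<\infty\).

  Finally, if \(n\) is the first index for which \(1\) and \(s\) lie in the same class of \(\cP_n\),
  then \(d_T(f(1),f(s))\le2\sum_{j<n}k_{j+1}\).  By~\eqref{eq:separation} and~\eqref{eq:kj},
  \[\EE\,d_T(f(1),f(s))\le K\sum_{j\ge0}2^{-j}k_{j+1}<\infty.\qedhere\]
\end{proof}

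\begin{lemma}
  \label{lem:coupling}
  If \(\Lambda\) has a tree model whose tree almost surely has at least three ends, then \(\Lambda\)
  is integrably measure equivalent to \(\F_2\).
\end{lemma}

\begin{proof}
  We first make the tree \(3\)-regular.  Let \(T'\) be the union of the bi-infinite geodesics of
  \(T\).  Call a vertex a \emph{branch vertex} if it has degree at least \(3\) in \(T'\).  Branch
  vertices exist by assumption.  Let every vertex of \(T\) choose a nearest branch vertex.  By~(T2)
  and mass transport between locations, each branch vertex is chosen finitely often.  So every ray
  in \(T'\) contains branch vertices.  Suppressing the vertices of degree \(2\) in \(T'\) thus gives
  a tree \(T''\) whose degrees are bounded and at least \(3\).  Its edges correspond to edge-disjoint
  paths of \(T\), so it satisfies~(T2) by the triangle inequality and mass transport.  If \(f''(g)\)
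  is the branch vertex chosen by \(f(g)\), then
  \(d_{T''}(f''(g),f''(h))\le d_T(f(g),f(h))+2\), so~(T3) holds as well.

  Next, replace each vertex of degree \(k>3\) by a path of \(k-2\) vertices with the same location,
  distributing the old edges so that all degrees become \(3\).  Values of \(f''\) at the old vertex
  are moved to one of the new ones.  This preserves~(T1)--(T3).  We may therefore assume that \(T\)
  is \(3\)-regular.

  Realize the model as an equivariant function \(\xi\mapsto(T_\xi,f_\xi)\) on a free probability
  measure-preserving \(\Lambda\)-space.  Identify \(\Gamma=\Z/2*\Z/2*\Z/2\) with the \(3\)-regular
  tree.  Let \(\Omega\) be the space of pairs \((\xi,\theta)\), where \(\theta:\Gamma\to T_\xi\) is
  an isomorphism of trees, with the commuting free actions
  \[\lambda(\xi,\theta)=(\lambda\xi,\lambda\circ\theta),\qquad
    \gamma(\xi,\theta)=(\xi,\theta\circ\gamma^{-1}).\]
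  The fiber over \(\xi\) is a torsor under the automorphism group of the \(3\)-regular tree.  Give it
  the Haar measure for which each set \(\{\theta:\theta(1)=v\}\) has mass \(1\).  The automorphism
  group is unimodular, so the resulting measure \(\mu\) on \(\Omega\) is invariant under both
  actions.  The sets
  \[X=\{(\xi,\theta):\theta(1)=f_\xi(1)\},\qquad Y=\{(\xi,\theta):a(\theta(1))=1\}\]
  are fundamental domains for \(\Gamma\) and \(\Lambda\), and the associated maps are
  \(\varphi=\theta^{-1}\circ f_\xi\) and \(\psi=a\circ\theta\).  We have \(\mu(X)=1\), and
  \(\norm{\varphi}_1<\infty\) by~(T3).  The sum \(\mu(Y)+\norm{\psi}_1\) is the expectation
  in~(T2).  Hence \(\Lambda\) is integrably measure equivalent to \(\Gamma\).  The group \(\Gamma\)
  contains \(\F_2\) with index \(2\), and integrable measure equivalence is an equivalence relation
  under which commensurable groups are equivalent~\cite{BFS}.
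\end{proof}

\begin{theorem}
  \label{thm:free}
  For a finitely generated nonamenable group \(\Lambda\), the following are equivalent.
  \begin{enumerate}
  \item \(\Lambda\) is integrably measure equivalent to \(\F_2\).
  \item \(\Lambda\) is an integrable measure subgroup of \(\F_2\).
  \item \(\Lambda\) is the fundamental group of a finite graph of groups whose edge groups are
    finite and whose vertex groups have summable profile.
  \end{enumerate}
\end{theorem}

\begin{proof}
  Clearly (1) implies~(2).  Assume~(2).  By Proposition~\ref{prop:one-sided}, \(\Lambda\) is the
  fundamental group of a finite graph of groups with finite edge groups and with finite or one-ended
  vertex groups.  Finite groups have summable profile.  The coupling restricts to an integrable
  coupling from each vertex group to \(\F_2\), because
  \(\int_Xd(\varphi_x(1),\varphi_x(g))\,d\mu\le d(1,g)\norm{\varphi}_1\).  So
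  Proposition~\ref{prop:profile} gives~(3).

  Assume~(3).  The vertex groups \(P_i\) are amenable, and so have at most two ends.  After
  splitting the two-ended ones, we may assume that Lemma~\ref{lem:model} applies to all of them.  The
  Bass--Serre tree has vertices \(gP_i\) and edges \(gC_e\), where the \(C_e\) are the edge groups.
  For each \(e\) there are indices \(i,i'\) and an element \(t_e\) with
  \(C_e\le P_i\cap t_eP_{i'}t_e^{-1}\) such that \(gC_e\) joins \(gP_i\) to \(gt_eP_{i'}\).  This
  tree has at least three ends, since otherwise \(\Lambda\) would fix a point or preserve a line, and
  would be amenable.

  On each coset \(gP_i\), place an independent copy of a tree model of \(P_i\) given by
  Lemma~\ref{lem:model}, translated by \(g\).  Its law does not depend on the coset representative.
  The copies are taken to be disjoint.  For each \(i\), their maps combine to a map \(f_i\) on
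  \(\Lambda\) with \(a(f_i(g))=g\).  For each coset \(gC_e\), choose \(h\in gC_e\) at random and join
  \(f_i(h)\) to \(f_{i'}(ht_e)\).  The resulting graph \(T\) is the Bass--Serre tree with every
  vertex replaced by a tree.  It is thus a tree with at least three ends.  The added edges have
  bounded length, and boundedly many of them meet each location, so~(T1) and~(T2) hold.

  Write \((i,g)\approx(i',g')\) if \(\EE\,d_T(f_i(g),f_{i'}(g'))<\infty\).  This is an equivalence
  relation, and \((i,g)\approx(i,gp)\) for all \(p\in P_i\).  For an edge \(gC_e\) as above,
  \[d_T\bigl(f_i(g),f_{i'}(gt_e)\bigr)\le1+\sum_{c\in C_e}
    \Bigl(d_T\bigl(f_i(g),f_i(gc)\bigr)+d_T\bigl(f_{i'}(gct_e),f_{i'}(gt_e)\bigr)\Bigr),\]
  so \((i,g)\approx(i',gt_e)\).  Since the Bass--Serre tree is connected, all pairs are equivalent.
  Thus \((T,f_1)\) is a tree model of \(\Lambda\), and Lemma~\ref{lem:coupling} gives~(1).
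\end{proof}

\section{An integrable orbit equivalence}
\label{sec:example}

For free abelian vertex groups, dyadic cubes can replace the random partitions, and the construction
can be arranged to give an orbit equivalence.

\begin{theorem}
  \label{thm:example}
  For every \(q\ge2\), the groups \(\Z^q*\Z\) and \(\F_2\) have free ergodic probability
  measure-preserving actions with the same orbits such that both orbit cocycles have word length in
  \(\LL^p\) for all \(p<q\).
\end{theorem}

\begin{proof}
  Let \(\Lambda=\Z^q*\langle t\rangle\), with generators \(e_1,\dots,e_q,t\), and let \(\Z_2\) denote
  the \(2\)-adic integers.  Let \(\Z^q\) act on \(\Z_2^q\) by translation, and let \(t\) act
  trivially.  Taking the product with a free action gives a free probability measure-preserving
  \(\Lambda\)-space \(X_0\) with a factor map \(\pi:X_0\to\Z_2^q\).  We discard the invariant null
  set \(\pi^{-1}(\Z^q)\) and write the action of \(\Z^q\) additively.  The \(\Lambda\)-distance from
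  \(x\) to \(\lambda x\) is the word length of \(\lambda\).

  The \emph{level} \(\ell(x)\) is the largest \(k\) with \(\pi(x)\in2^k\Z_2^q\).  The set
  \(\{\ell\ge k\}\) has measure \(2^{-qk}\), so \(2^\ell\in\LL^p\) for \(p<q\).  Let \(\rho_j(x)\) be
  the point of \(x+\Z^q\) whose image under \(\pi\) is obtained from \(\pi(x)\) by setting the binary
  digits \(0,\dots,j\) of every coordinate to zero and then adding \(2^je_1\).  It has level \(j\),
  lies within \(\Lambda\)-distance \(q2^{j+1}\) of \(x\), and satisfies
  \(\rho_{j+1}(\rho_j(x))=\rho_{j+1}(x)\).  Define the \emph{parent} of \(x\) to be
  \(\rho(x)=\rho_{\ell(x)+1}(x)\).  Each point has at most \(4^q\) children, and the ancestors of
  \(x\) are the points \(\rho_j(x)\) with \(j>\ell(x)\).

  The edges \(x\to\rho(x)\) form no cycle, since a vertex of least level on a cycle would have two
  parents.  We have \(\rho_j(x)=\rho_j(x+e_i)\) unless the digits \(0,\dots,j\) of the \(i\)-th
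  coordinate of \(\pi(x)\) are all \(1\).  So, outside a set of measure at most \(3\cdot2^{-j}\), the
  points \(x\) and \(x+e_i\) have a common ancestor of level \(j\) and are joined by a path of at
  most \(2j\) edges.  In particular, these edges form a spanning tree of almost every
  \(\Z^q\)-orbit.  Adding the edges \(x\to tx\) gives an oriented spanning tree \(T\) of almost every
  \(\Lambda\)-orbit.  For every generator \(s\), the function \(d_T(x,sx)\) has exponentially
  decaying tails.

  We now make \(T\) regular.  Let \(c_1,\dots,c_m\) be the children of a point \(v\), ordered
  lexicographically by their displacements from \(v\).  The edges with head \(v\) form a star with
  tails \(t^{-1}v,c_1,\dots,c_m\).  Replace this star by the path
  \[t^{-1}v\to c_1\to\dots\to c_m\to v.\]
  The stars partition the edges of \(T\), and each is replaced by a tree on the same vertices, so the
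  result \(T^*\) is again a spanning tree.  Every \(x\) has exactly two outgoing edges, one on the
  path of \(tx\) and one on the path of \(\rho(x)\).  It also has exactly two incoming edges, one on
  its own path and one on the path of \(\rho(x)\).  Moreover, \(d_{T^*}\le(4^q+1)d_T\).  All points
  on the path of \(v\) lie within \(\Lambda\)-distance \(q2^{\ell(v)+1}\) of \(v\), so the two edges
  leaving \(x\) have \(\Lambda\)-length at most
  \begin{equation}
    \label{eq:length}
    8q\bigl(2^{\ell(x)}+2^{\ell(tx)}\bigr).
  \end{equation}

  Call two edges of \(T^*\) \emph{linked} if they have the same head or the same tail.  Every edge is
  linked to exactly two others.  As \(T^*\) is a tree, the components of this relation are
  bi-infinite lines.  Color each line alternately by \(\alpha\) and \(\beta\), choosing between its
  two colorings by independent fair coins.  Every vertex then has one incoming and one outgoing edge
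  of each color.  Let \(X\) be the space of pairs consisting of a point of \(X_0\) and such a
  coloring of its orbit.  The group \(\Lambda\) acts freely on \(X\) by moving the point and keeping
  the coloring.  This action preserves the natural probability measure, because the law of the
  coloring depends only on the orbit.

  Let the generators of \(\F_2=\langle\alpha,\beta\rangle\) move the point along the outgoing edge of
  the corresponding color.  Since \(T^*\) is a spanning tree, this action is free and has the same
  orbits as \(\Lambda\).  It therefore preserves the measure.  Its word metric on orbits is
  \(d_{T^*}\), so the cocycle from \(\Lambda\) to \(\F_2\) has moments of all orders.
  By~\eqref{eq:length}, the cocycle from \(\F_2\) to \(\Lambda\) is in \(\LL^p\) for all \(p<q\).
  The two actions have the same invariant sets, and almost every ergodic component inherits these
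  properties.
\end{proof}

\begin{remark}
  \label{rem:gap}
  Restricted to \(\Z^q\), the cocycle above is a strict integrable embedding of a one-ended group
  into \(\F_2\).  This contradicts \cite[Prop.~3.5]{Bow}, on which \cite[Thm.~1.1]{Bow} rests.  The
  error is in Claim~1 of the proof of that proposition.  In the notation of
  Proposition~\ref{prop:profile}, the claim is that \(\int\abs{\partial F^j}\,d\mu\) is bounded
  independently of \(j\).  It is deduced from a bound on the expected number of edges whose images
  pass over a \emph{fixed} vertex of the tree.  That bound is correct, but it does not apply to the
  vertex \(\gamma_j(1)\), which depends on \(x\).  Mass transport controls only the ratios
  \(\abs{\partial F^j}/\abs{F^j}\), and this leads to the summability condition in
  Theorem~\ref{thm:free}.  The extension to end compactifications in \cite[Thm.~3.1]{Bow} does not
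  use this claim.
\end{remark}

\end{document}
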